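\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Gc}{\mathcal G}
\newcommand{\nf}{\mathfrak n}
\newcommand{\df}{\mathfrak d}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Random gravity waves on exponentially large tori]{Random 2D gravity waves near the kinetic time\\ on exponentially large tori}
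\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional gravity water waves system on a torus of size $R$, with Gaussian data of amplitude $\eps$. Deng, Ionescu and Pusateri constructed solutions up to time $\eps^{-8/3+}$, for $R$ bounded by a power of $1/\eps$. We show that, with high probability, the solution stays regular and uniformly close to a linear wave with a corrected dispersion relation up to time $\eps^{\delta}\min(\eps^{-4},\eps^{-2}R^{1/2})$, for every $1\le R\le\exp(\eps^{-c\delta})$. Thus the kinetic time $\eps^{-4}$ is reached up to an arbitrarily small power, and the amplitude only needs to be smaller than a negative power of $\log R$.

The proof combines a Wick-ordered expansion of the flow, a matroid argument for the resulting diagrams, and a stability theorem whose constants do not depend on $R$.
\end{abstract}

\maketitle
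\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Wave turbulence theory describes a statistically homogeneous field of waves of small amplitude $\eps$ on a domain of large size $R$. A rigorous treatment must first show that such a field stays regular and pointwise small for a long time. For cubic interactions the reference scale is the kinetic time $\eps^{-4}$, which Deng and Hani \cite{DH} reached for the Schr\"odinger equation in high dimensions.

One-dimensional problems have less favorable combinatorics, and water waves are also quasilinear. Deng, Ionescu and Pusateri \cite{DIP1,DIP2} combined a quintic energy inequality with an expansion in Feynman trees and obtained the lifespan $\eps^{-8/3+}$. They also exhibited diagrams that become large after that time. The results of \cite{Va,VW,Lu} for other one-dimensional models stop at the same exponent or earlier. In all these works $R$ is bounded by a power of $1/\eps$. In this paper we raise the exponent to $4$ and allow $R$ to be exponentially large.

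\subsection{The water waves equations}
Let $\T_R=\R/2\pi R\Z$, $\Z_R=R^{-1}\Z$ and $D=-i\partial_x$. The surface elevation $h$ and the trace $\phi$ of the velocity potential satisfy
\begin{equation}\label{ww}
\partial_th=G(h)\phi,\qquad \partial_t\phi=-h-\frac12\phi_x^2+\frac{(G(h)\phi+h_x\phi_x)^2}{2(1+h_x^2)},
\end{equation}
where $G(h)$ is the Dirichlet--Neumann operator of the infinitely deep domain below the graph of $h$. We take $h$ and $\phi$ with mean zero, and set $U=(h,\phi)$ and $u=h+i|D|^{1/2}\phi$.

\subsection{The random data problem and main result}
Let $g_k$ be independent standard complex Gaussians and let $\psi\ge0$. Define
\begin{equation}\label{lin}
\begin{split}
u_{\rm lin}(t,x)&=\frac{\eps}{2\pi R^{1/2}}\sum_{k\in\Z_R\setminus\{0\}}\sqrt{\psi(k)}\,g_k\,e^{i(kx-\omega_\psi(k)t)},\\
\omega_\psi(k)&=|k|^{1/2}+\frac{\eps^2k}{4\pi^2}\int_\R\sgn(k')|k'|^{1/2}\min(|k|,|k'|)\psi(k')\,dk'.
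\end{split}
\end{equation}
The data is $u(0)=u_{\rm lin}(0)$, as in \cite{DIP2}; we write $U_{\rm in}$ for the corresponding pair. The correction in $\omega_\psi$ is the frequency shift of Longuet-Higgins and Phillips \cite{LP}.

\begin{thm}\label{main}
There is an absolute constant $c_0>0$ with the following property. Let $\delta\in(0,1/10]$, let $s_0\ge1$ be an integer, and put $\sigma=c_0\delta$. There are $N_0$ and $\eps_0>0$, depending on $\delta$ and $s_0$, such that the following holds. Assume
\[
\|\psi\|_{C^4}\le1,\qquad 0\le\psi(k)\le\langle k\rangle^{-N_0},\qquad 0<\eps\le\eps_0,\qquad 1\le R\le\exp(\eps^{-\sigma}),
\]
and set
\[
T=\eps^{\delta}\min\big(\eps^{-4},\,\eps^{-2}R^{1/2}\big).
\]
Then, with probability at least $1-\exp(-\eps^{-\sigma})$, the system \eqref{ww} has a classical solution on $[0,T]$ with $u(0)=u_{\rm lin}(0)$, and for all $t\in[0,T]$
\[
\|u(t)\|_{C^{s_0}}\le\eps^{1-\delta},\qquad \|u(t)\|_{H^{s_0}}\le\eps^{1-\delta}R^{1/2},\qquad \|u(t)-u_{\rm lin}(t)\|_{C^{s_0}}\le\eps^{1+\delta/10}.
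\]
\end{thm}

\subsection{Remarks}
(1) {\it The size of the torus.} The condition $\eps\le R^{-\theta_0}$ of \cite{DIP2} is replaced by $\eps\le(\log R)^{-1/\sigma}$. Some logarithmic condition is needed for pointwise smallness, since the maximum of the data is of order $\eps\sqrt{\log R}$ for large $R$.

(2) {\it The lifespan.} For $R\ge\eps^{-4}$ we obtain $T=\eps^{-4+\delta}$. For $R<\eps^{-4}$ we obtain $T=\eps^{-2+\delta}R^{1/2}$, which allows the waves to travel around the torus many times. This is at least $\eps^{-3+\delta}$ whenever the total energy $\eps^2R$ is large, and it improves on \cite{DIP2} for $R\ge\eps^{-4/3-}$. For smaller $R$ we claim no improvement.

(3) {\it What is not proved.} We do not reach $\eps^{-4+\delta}$ when $R\ll\eps^{-4}$, nor the time $\eps^{-6}$ on which five-wave resonances should change the spectrum. Heuristically, each wave acquires a random phase of size $\eps^2(t^{1/2}+tR^{-1/2})$. We therefore expect that no approximation of the form \eqref{lin} holds much beyond $\eps^{-\delta}T$.

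(4) {\it The profile.} We use four derivatives of $\psi$, in Lemma \ref{sink} only, where \cite{DIP2} uses one. Our bounds hold in norms of order $s_0$ much smaller than $N_0$.

\subsection{Main ideas of the proof}
As in \cite{DIP2}, we construct an accurate approximate solution and then compare it with the true one. We do not use the estimates of \cite{DIP1,DIP2}.

$\bullet$ {\it Wick ordering.} We expand the evolution of observables in creation and annihilation operators; compare \cite{LM,GP}. The cancellation between irregular chains found in \cite{DH} then becomes the vanishing of a single kernel. One conjugation removes the quartic terms that create no particle. After these two steps every diagram can be bounded in absolute value. Time integrals are handled by the dyadic splitting of \cite{BDH}.

$\bullet$ {\it Strands.} We use the normal form of Craig and Sulem \cite{CS16}. Its quartic part vanishes near the Benjamin--Feir resonances, a fact going back to \cite{DZ,CW}. Each quartic vertex can thus be cut into two strands that exchange momentum, in the spirit of the cuts in \cite{DIP2}. We replace the counting algorithm by a matroid argument, which produces two disjoint forests in the graph of exchanges.

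$\bullet$ {\it Stability uniformly in $R$.} The quintic energy inequality stops at time $\eps^{-3}$, and estimates in $H^s(\T_R)$ lose powers of $R$. We estimate the linearized equation in weighted norms instead. Low frequencies are controlled by duality, intermediate ones by conservation of wave action, and the highest ones by bounding the stretching of the surface. A Nash--Moser iteration, used for water waves by Lannes \cite{La}, concludes. Two frequency scales, with separate arguments for low and high frequencies, also appear in \cite{Lu}.

\subsection{Organization}
Section \ref{prelim} reduces the theorem to Propositions \ref{approx} and \ref{stab}. The first is proved in Section \ref{random}, using the counting estimate of Section \ref{count}. The second is proved in Section \ref{remainder}. Section \ref{nf} contains the normal form computation.

\section{Preliminaries and strategy of the proof}\label{prelim}

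\subsection{Some notation}
The letter $C$ denotes absolute constants, and $c_0$ is chosen small compared with all of them. Implicit constants may depend on $\delta$ and on the integer parameters, but never on $\eps$ or $R$. We write $\|\cdot\|_s$ for the norm of $C^s([0,T]\times\T_R)$, or of $C^s(\T_R)$ for functions of $x$. Set
\[
K=\eps^{-\sigma},\qquad \ell=1+\log R\le2K,\qquad \Lambda=\min(T,R)^{1/4}.
\]
The definition of $T$ gives
\begin{equation}\label{small}
\eps\Lambda\le\eps^{\delta/4},\qquad \eps^2T\Lambda^{-2}\le\eps^{\delta/2},\qquad 1\le\Lambda^2\le\min(T,R).
\end{equation}
Fix an even cutoff $\varphi\in C_c^\infty(-2,2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$, and put $\Pi=\varphi(D/K)$. The Hilbert transform $H=-i\sgn D$ satisfies $|D|=H\partial_x$, and its norm on $C^{1/2}(\T_R)$ is $O(\ell)$. We write \eqref{ww} as $\Fc(U):=\partial_tU-\Nc(U)=0$, and set
\[
B=\frac{G(h)\phi+h_x\phi_x}{1+h_x^2},\qquad V=\phi_x-Bh_x,\qquad a=1+B_t+VB_x .
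\]

\subsection{The Dirichlet--Neumann operator}
We record standard facts, keeping track of $R$.

\begin{lem}\label{DN}
There is an absolute $d_0$ such that the following holds when $\ell\|h\|_{d_0}$ is small.

(i) There is an increasing map $\alpha(t,\cdot)$, with $\|\alpha-x\|_s\lesssim\ell\|h\|_{s+d_0}$, such that
\begin{equation}\label{conf}
G(h)f=\alpha_x\big(|D|(f\circ\alpha^{-1})\big)\circ\alpha=|D|f+S_\alpha f .
\end{equation}
The kernel of $S_\alpha$ on $\R$ is $-\frac1\pi\partial_x\partial_{x'}\log\frac{\alpha(x)-\alpha(x')}{x-x'}$. Its derivatives of order $j$ are bounded by $C_j\|\alpha-x\|_{j+3}\langle x-x'\rangle^{-2}$.

(ii) With $\zeta=\dot h$ and $\Theta=\dot\phi-B\dot h$, the equation $D\Fc(U)\dot U=(f_1,f_2)$ is equivalent to
\begin{equation}\label{linear}
\partial_t\zeta+\partial_x(V\zeta)-G(h)\Theta=f_1,\qquad \partial_t\Theta+V\Theta_x+a\zeta=f_2-Bf_1 .
\end{equation}

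(iii) Let $\Nc_r$ be the Taylor term of $\Nc$ of degree $r$, and suppose $A=\ell^C\|(h,\phi_x)\|_{s+CM}$ is small. Then $\|\Nc(U)-\sum_{r\le M}\Nc_r(U)\|_s\lesssim A^{M+1}$. The corresponding remainder for $D\Nc(U)^T$ maps $H^{CM}$ to $H^1$ with norm $O(A^M)$.
\end{lem}

\begin{proof}
Solve $y(\alpha)=h(\alpha+Hy(\alpha))$ by contraction in H\"older norms. Then $\alpha+Hy+iy$ is the trace of a conformal map from the lower half-plane onto the fluid domain. Let $\alpha(x)$ be the inverse of $\alpha\mapsto\alpha+Hy$. To bound derivatives, differentiate the fixed point equation, invert $1-h_xH$ by a Neumann series, and use induction and interpolation. The first identity in \eqref{conf} is conformal invariance. The second follows by changing variables in $|D|f(x)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{f(x)-f(x')}{(x-x')^2}dx'$.

Differentiating the harmonic extension with respect to the domain gives the formula $d_hG(h)[\dot h]\phi=-G(h)(B\dot h)-\partial_x(V\dot h)$ of \cite{La}, and (ii) follows by substitution. By the same formula, $\partial_\tau^j\Nc(\tau U)$ is a finite sum of compositions of $O(j)$ operators, each equal to $G(\tau h)$, $\partial_x$ or a multiplication. Part (i) and Taylor's formula give (iii).
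\end{proof}

In particular $\Nc$ and its derivatives satisfy tame estimates in the norms $\|\cdot\|_s$, with a fixed loss of derivatives and factors $\ell^C$. They depend on $\phi$ only through $\phi_x$.

\subsection{Normal form reduction}
The system \eqref{ww} has the Hamiltonian $\Hc=\frac12\int(h^2+\phi G(h)\phi)$, with Taylor terms $\Hc_r$. Let $\Xc_0$ be differentiation along the Hamiltonian vector field of $\mathcal K=\frac12\int(Hh)^2|D|\phi$. Define the formal series $\widetilde\Hc=e^{-\Xc_0}\Hc$.

Write $u=\eps R^{-1/2}\sum z_ke^{ikx}$. A {\it label} is a pair $b=(p,\iota)$, consisting of a momentum $p\in\Z_R\setminus\{0\}$ and a type $\iota=\pm1$. We put
\[
z_{(p,+)}=z_p,\qquad z_{(p,-)}=\overline{z_{-p}},\qquad \bar b=(-p,-\iota),\qquad y_b=\iota|p|^{1/2}.
\]
Sums over $(b_1,\dots,b_r)$ are restricted by $p_1+\dots+p_r=0$ unless stated otherwise.

\begin{prop}\label{normal}
We have $\widetilde\Hc_3=0$. For $r\ge4$,
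\begin{equation}\label{Hr}
\widetilde\Hc_r=\pi\eps^rR^{1-r/2}\sum M_r(b_1,\dots,b_r)z_{b_1}\cdots z_{b_r},\qquad |M_r|\le C_r\max|y_j|^{2r-5}\min|y_j|,
\end{equation}
with $M_r$ symmetric. The symbol $M_4$ vanishes unless exactly two momenta are positive, and
\begin{equation}\label{M4}
M_4=\tfrac1{48}\,(y_1y_2+y_3y_4)\min_jy_j^2\qquad\text{if }p_1,p_2>0>p_3,p_4 .
\end{equation}
\end{prop}

The stretching of the surface also has a normal form; compare \cite{Wu}. Let $\Mc(f,g)=f|D|g+g|D|f-|D|(fg)$ and
\[
J=-|D|h+\tfrac12(|D|h)^2-\Mc(h,|D|h)-\Mc(|D|\phi,|D|\phi).
\]

\begin{lem}\label{Jlem}
If time derivatives are computed from \eqref{ww}, then $(\partial_t+V\partial_x)J-V_x$ has no linear or quadratic terms.
\end{lem}

\begin{proof}
Up to cubic terms, $h_t=|D|\phi-|D|(h|D|\phi)-(h\phi_x)_x$ and $V=\phi_x-h_x|D|\phi$. Hence the first two terms of $J$, together with $-V_x$, contribute $-\partial_x\Mc(h,\phi_x)$. The symbol of $\Mc$ vanishes for frequencies of equal sign. So this contribution equals $\Mc(h,|D|^2\phi)-\Mc(|D|h,|D|\phi)$, which is the derivative of $\Mc(h,|D|h)+\Mc(|D|\phi,|D|\phi)$ along the linear flow.
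\end{proof}

We denote the cubic part of $(\partial_t+V\partial_x)J-V_x$ by $\Cc(U)$.

\subsection{Propagation of randomness and stability}

\begin{prop}[Propagation of randomness]\label{approx}
Let $M_*,s_*$ be large integers. Suppose $N_0$ is large and $\eps$ is small, depending on $\delta,M_*,s_*$. Then, with probability at least $1-e^{-K}$, there is a smooth $U^a$ on $[0,T]\times\T_R$ with the following properties.
\begin{itemize}
\item[(A1)] $\|(h^a,\phi^a_x,u^a)\|_{s_*}\le\eps^{1-C\sigma}$ and $\sup_t\|u^a(t)-u_{\rm lin}(t)\|_{s_*}\le\eps^{1+\delta/8}$.
\item[(A2)] $\|\Fc(U^a)\|_{s_*}+\|U^a(0)-U_{\rm in}\|_{s_*}\le\eps^{M_*}$.
\item[(A3)] Let $t\le T$, $x_0\in\T_R$, and let $F(\dot U)$ be $\Pi\dot h(x_0)$ or $\Pi\dot\phi_x(x_0)$. There is a function $Y$ on $[0,t]$ with $\langle Y(t),\cdot\rangle=F$ and
\[
\|Y(s)\|_{H^{d_0}}\le\eps^{-1},\qquad\|\partial_sY+D\Nc(U^a)^TY\|_{H^1}\le\eps^{200}.
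\]
\item[(A4)] $\|\int_I\Cc(U^a)\,dt\|_2\le\eps^{3-C\sigma}\Lambda$ for every interval $I\subset[0,T]$ with $|I|\le\Lambda^2$.
\end{itemize}
\end{prop}

\begin{prop}[Stability]\label{stab}
There are $M_*$ and $s_*>s_0$, depending only on $\delta$ and $s_0$, with the following property. If $\eps$ is small and $U^a$ satisfies (A1)--(A4), then \eqref{ww} has a solution on $[0,T]$ with data $U_{\rm in}$, and $\|U-U^a\|_{s_0+1}\le\eps^{200}$.
\end{prop}

Theorem \ref{main} follows from these two propositions, because $|D|^{1/2}$ maps $C^{s_0+1}$ to $C^{s_0}$ uniformly in $R$ and $\|f\|_{H^{s_0}}\lesssim R^{1/2}\|f\|_{s_0}$.

\section{Propagation of randomness: proof of Proposition \ref{approx}}\label{random}

\subsection{Truncation and renormalization}
Fix $M$ large in terms of $M_*$ and $\delta$. Then fix $K_0=\eps^{-\sigma'}$, with $\sigma'>0$ so small that $K_0^{s_*+CM}\le K$. We use the truncated data
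\[
z_k=\sqrt{\nu(k)}\,g_k,\qquad \nu(k)=\psi(k)\varphi(k/K_0)^2/4\pi^2 .
\]
With $\nu_b=\nu(\iota p)$ we have $\mathbb Ez_bz_{b'}=\nu_b\mathbf 1_{b'=\bar b}$. We keep only labels with $|p|\le8K$, and multiply $M_r$ and the symbol of $\mathcal K$ by $\prod_j\varphi(p_j/4K)$.

Write $\partial_b=\partial/\partial z_b$. On polynomials in $z$, the vector fields of $\Hc_2$ and $\widetilde\Hc_r$ act as $\Lc_y=-i\sum y_bz_b\partial_b$ and $\eps^{r-2}\Lc_r$, where
\begin{equation}\label{Lr}
\Lc_r=irR^{1-r/2}\sum M_r(b_1,\dots,b_r)\,y_{b_1}z_{b_2}\cdots z_{b_r}\partial_{\bar b_1}.
\end{equation}
The vector field of $\mathcal K$ acts as $\eps\Xc$, where $\Xc$ has the same form with $r=3$ and a symbol of size $O(K^{1/2})$.

Contract two of the three factors $z$ in $\Lc_4$ with their covariance. By \eqref{M4}, the terms that change the type cancel, and we obtain
\[
\Lc_\gamma=-i\sum_b\gamma(p)z_b\partial_b,\qquad \gamma(p)=\varphi\Big(\frac p{4K}\Big)^2\,\frac pR\sum_k\sgn(k)|k|^{1/2}\min(|p|,|k|)\nu(k).
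\]
The second difference quotients of $\gamma$ on $\Z_R$ are $O(K^C)$. We may therefore extend $\gamma$ to an odd function on $\R$ with $C^{1,1}$ norm $O(K^C)$. Put $\omega_b=y_b+\eps^2\gamma(p)$ and $\Lc_\omega=\Lc_y+\eps^2\Lc_\gamma$. With a formal parameter $\lambda$, define
\begin{equation}\label{Ut}
\Lc=\Lc_\omega+(\lambda\eps)^2(\Lc_4-\Lc_\gamma)+\sum_{r\ge5}(\lambda\eps)^{r-2}\Lc_r,\qquad \Uc_t=e^{\lambda\eps\Xc}e^{t\Lc}e^{-\lambda\eps\Xc}.
\end{equation}
We write $[\lambda^n]$ for the coefficient of $\lambda^n$.

\subsection{Wick ordering and vertices}
Define the creation operators $c_b=z_b-\nu_b\partial_{\bar b}$. They commute, and $[\partial_b,c_{b'}]=\mathbf 1_{b=b'}$. The products $c_{b_1}\cdots c_{b_n}1$ are the Wick monomials. They diagonalize $\Lc_\omega$, and for an unrestricted sum
\begin{equation}\label{wick}
\mathbb E\Big|\sum f(b_1,\dots,b_n)c_{b_1}\cdots c_{b_n}1\Big|^2\le n!\sum|f|^2 .
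\end{equation}

Substitute $z_b=c_b+\nu_b\partial_{\bar b}$ in \eqref{Lr} and move the derivatives to the right. This gives a finite sum of {\it vertices}
\[
R^{1-r/2}\sum m(b_1,\dots,b_r)\,c_{b_{i+1}}\cdots c_{b_r}\,\partial_{\bar b_1}\cdots\partial_{\bar b_i},\qquad i\ge1 .
\]
We call $b_1,\dots,b_r$ the {\it legs}; the first $i$ are annihilators and the others are creators. A vertex without creators is a {\it sink}. The {\it order} $j$ of a vertex is the power of $\eps$ that multiplies it. Its {\it phase} is $\Omega=\sum\omega_{b_l}$.

Self-contractions produce pairs of legs $b,\bar b$ that carry no operator. For $j\le3$ we keep them as loops. For $j\ge4$ we sum them into the kernel $m$, which costs a factor $O(K)$ each. In all cases $r\equiv j\pmod 2$.

We write $A\la A'$ if $A\lesssim K^{C(1+\mathsf j)}A'$, where $\mathsf j$ is the total order of the vertices involved. This absorbs logarithms of $1/\eps$. All kernels satisfy $|m|\la1$.

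The sink in $\Lc_4$ has kernel $iM_4\Sigma$, where $\Sigma=\sum_ly_l\prod_{i\ne l}\nu_i$. Put $\Omega_0=y_1+\dots+y_4$.

\begin{lem}\label{sink}
We have $M_4\Sigma=\Omega_0\mathsf s$. The symbol $\mathsf s$ is symmetric, invariant under $b\mapsto\bar b$, and has norm $O(K^C)$ in $C^{1/2}$ as a function of the momenta.
\end{lem}

\begin{proof}
Let $p_1,p_2>0>p_3,p_4$ and $(v_1,\dots,v_4)=(y_1,y_2,-y_3,-y_4)$. Then $\nu_l=\Psi(v_l)$, where $\Psi(v)=\nu(v|v|)$. This function is $C^{1,1}$, and it is $C^4$ on each closed half-line. With $P(v,v')=v\Psi(v')+v'\Psi(v)$ and $Q(v,v')=\Psi(v)\Psi(v')$,
\[
\Sigma=P(v_1,v_2)Q(v_3,v_4)-P(v_3,v_4)Q(v_1,v_2).
\]
Since $v_1^2+v_2^2=v_3^2+v_4^2$, we can write $v_1+iv_2=\varrho e^{i(\pi/4+\beta)}$ and $v_3+iv_4=\varrho e^{i(\pi/4+\beta')}$. Then $\Omega_0=\sqrt2\varrho(\cos\beta-\cos\beta')$.

The functions $P,Q$ are even in $\beta$, and they are $C^4$ near $\beta=0,\pi$. An even $C^4$ function is a $C^2$ function of the square \cite{Wh}. Hence $P,Q$ are $C^{1,1}$ in $\cos\beta$. Similarly $\partial_\varrho P,\partial_\varrho Q$ are Lipschitz in $\cos\beta$. So $\Sigma/(\cos\beta-\cos\beta')$ is Lipschitz in $(\varrho,\beta,\beta')$. The remaining factor $M_4/\varrho$ is Lipschitz, is $O(\varrho^3)$, and vanishes when some $v_l$ does. Thus $\mathsf s$ is Lipschitz in $y$, hence $C^{1/2}$ in $p$, with all constants $O(K^C)$.
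\end{proof}

Define $\Sc=(\lambda\eps)^2R^{-1}\sum\mathsf s\,\partial_{\bar b_1}\cdots\partial_{\bar b_4}$ and $\widetilde\Lc=e^{-\Sc}\Lc e^{\Sc}$, so that
\begin{equation}\label{word}
\Uc_t=e^{\lambda\eps\Xc}e^{\Sc}e^{t\widetilde\Lc}e^{-\Sc}e^{-\lambda\eps\Xc}.
\end{equation}
A commutator of two vertices is a sum of vertices. Hence $\widetilde\Lc-\Lc_\omega$ is a sum of vertices of order $j\ge2$, each carrying a power of $\lambda$ between $1$ and $j$. We call these vertices {\it timed}. The vertices of $\Xc$ and $\Sc$, of orders $1$ and $2$, are {\it instantaneous}.

\begin{lem}\label{vert}
The timed vertices have the following properties.
\begin{itemize}
\item[(V2)] A vertex of order $2$ has four legs, two with positive momentum. It has no loop and is not a sink. If it has exactly two annihilators $b,b'$, with momenta of opposite signs, then $|m|\la|y_b+y_{b'}|$.
\item[(V3)] A vertex of order $3$ has five legs, and $|m|\la\min|y_l|$.
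\item[(V4)] Suppose the legs of a sink of order $4$ are split into pairs of opposite type, with momentum sums $\xi_i$. Then $|m|\la\max|\xi_i|^{1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
In order $2$, the loop is cancelled by $\Lc_\gamma$. The sink is cancelled by $[\Lc_y,\Sc]$, whose kernel is $-i\Omega_0\mathsf s$. The symmetrized kernel with two annihilators is a multiple of $M_4(y_b\nu_{b'}+y_{b'}\nu_b)$. If $b$ has the positive momentum, then $\nu_b=\Psi(y_b)$ and $\nu_{b'}=\Psi(-y_{b'})$. This gives (V2). The conjugation does not change the terms of order $3$, so (V3) follows from \eqref{Hr}.

The sinks of order $4$ come from $\Lc_6$, $[\Lc_4-\Lc_\gamma,\Sc]$ and $[\Lc_\gamma,\Sc]$. In the first case the symmetrized kernel is a bounded function times $\sum_ly_l\prod_{i\neq l}\nu_i$. In the other cases it is a contraction of $\mathsf s$ with a kernel built from $M_4,y,\nu,\gamma$. The displayed factor and these contractions are symmetric, $C^{1/2}$, and odd under $b\mapsto\bar b$. After exchanging the two legs of each pair, the conjugate configuration has the original types, and its momenta differ from the original ones by at most $\max|\xi_i|$. This gives (V4).
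\end{proof}

\subsection{Diagrams and main estimates}
Consider an observable given by an unrestricted sum
\begin{equation}\label{obs}
F=R^{-d/2}\sum f(b_1,\dots,b_d)z_{b_1}\cdots z_{b_d},\qquad d\in\{1,3\},\quad|f|\le1 .
\end{equation}
Let $\nabla=(\partial_b)_b$, with values in $\ell^2$. We expand $\Uc_tF$ and $\Uc_s\nabla\Uc_{t-s}F$ using \eqref{word} and Duhamel's formula. A timed vertex inserted at time $t_v$ contributes $e^{\pm it_v\Omega_v}$. These times are integrated over simplices.

\begin{lem}\label{boxes}
Up to a null set, $\{t>t_1>\dots>t_n>0\}$ is a countable disjoint union of boxes, with side lengths $\tau_1,\dots,\tau_n\le t$ satisfying
\[
\sum_{\rm boxes}\prod_i\min(\tau_i,\tau_i^{1/2})\lesssim\min\big(t^n,\,t^{n/2}\log^n(2+t)\big).
\]
\end{lem}

\begin{proof}
Bisect $[0,t]$ repeatedly until the points $t_i$ do not all lie in the same half, and then continue in each half. The sum $S_n(t)$ satisfies $S_1(t)=\min(t,t^{1/2})$ and
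\[
S_n(t)=\sum_{l\ge0}2^l\sum_{0<i<n}S_i(2^{-l-1}t)S_{n-i}(2^{-l-1}t).
\]
The bound follows by induction on $n$.
\end{proof}

Fix a sequence of vertices and a box for each simplex. Fix also the Wick expansion of $F$ and the creator on which each derivative acts. The resulting term is a Wick polynomial. By \eqref{wick}, its second moment is bounded by the square of the $\ell^2$ norm of its kernel.

We represent this square by a connected graph, the {\it diagram}. List the vertices in the order in which they are applied, followed by their mirror images in the reverse order. Join each annihilator to the creator on which it acts. Join every other creator, including the one removed by $\nabla$, to its mirror image. The two copies of $F$ form a single vertex with $2d$ legs, the {\it root}, which is regarded as preceding and following the whole list.

Apart from loops, each leg points backward or forward in the list. A vertex in the first half has a backward leg, and one in the second half has a forward leg. By (V2), a timed vertex of order $2$ has both.

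A {\it decoration} gives conjugate labels to the two ends of every edge, with total momentum zero at every vertex. Let $\chi$ be the circuit rank, that is, edges minus vertices plus components. The powers of $R$ combine to $R^{-\chi}$. Omitting the powers of $\eps$, the second moment is therefore $\lesssim\mathfrak A$, where
\[
\mathfrak A=R^{-\chi}\sum_{\rm decorations}\prod_vw_v,\qquad
w_v=\begin{cases}|m_v|\min(\tau_v,|\Omega_v|^{-1}),&v\text{ timed},\\ |m_v|,&v\text{ instantaneous},\\ 1,&v\text{ the root}.\end{cases}
\]
Put $\tau^*=\min(\max(\tau,1),R)$ and $q(\tau)=\tau/\sqrt{\tau^*}$. Note that $\tau^*\le\Lambda^4$ for $\tau\le T$. For a vertex of order $j$ define
\[
B_v=q(\tau_v)\Lambda^{j-2}\quad(v\text{ timed}),\qquad B_v=\Lambda^j\quad(v\text{ instantaneous}).
\]

\begin{prop}\label{diagram}
We have $\mathfrak A\la\prod_vB_v$, the product being over the vertices other than the root. There is an extra factor $\Lambda^{-2}$ in each of these cases:
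\begin{itemize}
\item[(a)] an instantaneous vertex is adjacent to the root;
\item[(b)] $d=3$, and the root has weight $\min(1,\Lambda^{-2}|\Omega_F|^{-1})$, where $\Omega_F$ is the sum of $\omega_b$ over the legs of the first copy of $F$.
\end{itemize}
\end{prop}

We prove this in Section \ref{count}. It gives the following moment bounds.

\begin{prop}\label{moments}
For $F$ as in \eqref{obs} and $0\le s\le t\le T$,
\[
\big\|[\lambda^n]\Uc_tF\big\|_{L^2(\mathbb P)}+\big\|[\lambda^n]\Uc_s\nabla\Uc_{t-s}F\big\|_{L^2(\mathbb P;\ell^2)}\lesssim K^C\eps^{n\delta/5}.
\]
If $d=3$, $I\subset[0,T]$ and $|I|\le\Lambda^2$, then $\|\int_I[\lambda^n]\Uc_tF\,dt\|_{L^2(\mathbb P)}\lesssim K^C\Lambda\eps^{n\delta/5}$.
\end{prop}

\begin{proof}
Each term has norm $\la\prod\eps^{j_v}B_v$, with the product over the first half of the list. We have $q(\tau)\le\min(\tau,\tau^{1/2})T^{1/2}\Lambda^{-2}$. After summing over boxes by Lemma \ref{boxes}, a timed vertex contributes $\eps^2T\Lambda^{-2}(\eps\Lambda)^{j-2}$. An instantaneous vertex contributes $(\eps\Lambda)^j$. By \eqref{small} both are at most $\eps^{j\delta/4}$. The total order is at least $n$, and the powers of $K$ are absorbed because $c_0$ is small.

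For the last claim, let $t_0=\min I$ and write $e^{t\widetilde\Lc}=e^{t_0\widetilde\Lc}e^{(t-t_0)\widetilde\Lc}$ in \eqref{word}. We must gain $\Lambda^{-1}$ over the trivial bound for the integral. For a vertex of $e^{(t-t_0)\widetilde\Lc}$, the factor $\eps^2T\Lambda^{-2}$ improves to $\eps^2\Lambda\le\eps^{\delta/2}\Lambda^{-1}$, since $|I|\le\Lambda^2\le R$. If a vertex comes from $e^{-\Sc}e^{-\lambda\eps\Xc}$, we use Proposition \ref{diagram}(a). In the remaining terms, $t$ appears only in $e^{(t-t_0)\Lc_\omega}F$. Its integral multiplies $f$ by $O(\min(\Lambda^2,|\Omega_F|^{-1}))$, and we use Proposition \ref{diagram}(b).
\end{proof}

\subsection{The approximate solution}
The operator $\Uc_t$ is composition with a formal flow. Let $U^\lambda=\sum\lambda^nU_n$ be its trajectory from the truncated data. The coefficient of $\lambda^j$ in the vector field has degree at most $j+1$. Hence $U_n$ has degree at most $n+1$ in the Gaussians and frequencies at most $2(n+1)K_0$. So the cutoffs at $4K$ play no role for $n\le M$. By the definition of $\widetilde\Hc$, modulo $\lambda^{M+1}$,
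\begin{equation}\label{formal}
\partial_tU^\lambda=\sum_{r\ge1}\lambda^{r-1}\Nc_r(U^\lambda)+(1-\lambda^2)\eps^2\sum_{j\ge0}\lambda^jQ_j(U^\lambda).
\end{equation}
Here $j!Q_j$ is the $j$-fold Lie bracket of the vector field of $\mathcal K$ with $-i\gamma(D)$. Thus $Q_j$ has degree $j+1$. It is built from products, $H$, $|D|$ and $\gamma(D)$, and it involves $\phi$ only through $\phi_x$.

For $F$ as in (A3), let $Y^\lambda(s)=\Uc_s\nabla\Uc_{t-s}F=\sum\lambda^nY_n(s)$. We identify it, through the $L^2$ pairing, with a pair of functions of mean zero. It is the differential at $U^\lambda(s)$ of $F$ composed with the formal flow. So it solves the transposed linearization of \eqref{formal}, and $Y^\lambda(t)=F$ on functions of mean zero. For $n\le M$ the frequencies of $Y_n$ are at most $3K$.

By hypercontractivity \cite{Ja}, a Hilbert-valued Gaussian polynomial of degree at most $n$ exceeds $K^n$ times its $L^2$ norm with probability $O(e^{-c_nK^2})$. We apply this, with Proposition \ref{moments}, on a net of $(R/\eps)^{C_M}$ values of the parameters $x,x_0,s,t,I$. Such a net suffices: on the event that $|g_k|\le K$ for $|k|\le2K_0$, all quantities are Lipschitz in the parameters with constants polynomial in $R/\eps$. Put $\eta=\eps^{\delta/6}$. Since $\log R\le K$, outside an event of probability $\frac12e^{-K}$ we have, for $n\le M$,
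\begin{equation}\label{event}
\|u_n\|_0\le\eps^{1-C\sigma}\eta^n,\qquad \|Y_n\|_{L^2}\le K^C\eta^n,\qquad \Big\|\int_I[\lambda^n]\Cc(U^\lambda)\,dt\Big\|_0\le\eps^{3-C\sigma}\Lambda\eta^n .
\end{equation}
Each space derivative of $u_n$ costs $O(K_0)$, and by \eqref{formal} so does each time derivative. By the choice of $K_0$, the first and third bounds hold with $s_*+CM$ derivatives, after increasing $C$.

Set $U^a=\sum_{n\le M}U_n$ and $Y=\sum_{n\le M}Y_n$. Sum the coefficients of $\lambda^0,\dots,\lambda^M$ in \eqref{formal}. The last term telescopes to two coefficients, of orders $M-1$ and $M$. The first term differs from $\Nc(U^a)$ by the Taylor remainder of Lemma \ref{DN}(iii) and by finitely many multilinear terms of order greater than $M$. Each additional argument $U_n$ in a multilinear term raises the order by $n+1$ and costs at most $K^C\eps^{1-C\sigma}\eta^n\le\eta^{n+1}$. Hence $\|\Fc(U^a)\|_{s_*}\lesssim K^C\eta^{M-1}$. The same comparison gives (A4).

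The same argument bounds $\partial_sY+D\Nc(U^a)^TY$ in $H^1$ by $O(K^C\eta^{M-1})$. No projection onto mean zero is needed here, because $D\Nc(U)$ maps constants to constants. When $F=\Pi\dot h(x_0)$, we add to $Y$ the exact solution $((2\pi R)^{-1},0)$, which accounts for the mean of $\dot h$. This proves (A3).

Finally, $u^a(0)$ is the truncated data, and $u_0$ is the linear wave with frequencies $|k|^{1/2}+\eps^2\gamma(k)$. For $|k|\le2K_0$ these differ from $\omega_\psi(k)$ by $O(\eps^2K^C(R^{-1}+K_0^{2-N_0}))$, and $\eps^2T/R\le\eps^\delta$. Apply the Gaussian tail bound and a net argument to this difference, and to each dyadic block of the discarded frequencies. If $N_0$ is large, then outside an event of probability $\frac12e^{-K}$ the discarded part is at most $\eps^{M_*+1}$ and $\sup_t\|u_0-u_{\rm lin}\|_{s_*}\le\eps^{1+\delta/2}$. Together with \eqref{event}, this proves (A1) and (A2).\qed

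\section{Strands and the counting estimate}\label{count}

We prove Proposition \ref{diagram}. We fix the types of all legs. A sum over $f$ free momenta is always normalized by $R^{-f}$, so that the normalized sum of $1$ is $\la1$.

\subsection{Base counting estimates}
The first two estimates below are similar to the two- and three-vector bounds of \cite{DIP2}.

\begin{lem}\label{base}
Let some legs of a timed vertex vary with the sum $\xi$ of their momenta fixed, and keep the other legs fixed. Put $w=\min(\tau,|\Omega|^{-1})$.
\begin{itemize}
\item[(i)] For two legs of equal type, $\sum w\la q(\tau)$. For two legs of opposite type, $\sum w\la\min(\tau,|\xi|^{-1})+\tau/R$.
\item[(ii)] For three or more legs, $\sum w\la\tau/\tau^*$.
\item[(iii)] For two legs of a vertex of order $3$, $\sum|m|w\la q(\tau)$.
\end{itemize}
\end{lem}

\begin{proof}
Assume $\tau\ge1$, as otherwise the bounds are trivial. The derivative of $\omega_b$ in $p$ is $v(\iota p)$, where $v(k)=\frac12\sgn(k)|k|^{-1/2}+\eps^2\gamma'(k)$. For $|k|\le8K$ this function has the sign of $k$, and $|v|\ge K^{-C}$ and $v'\le-K^{-C}$ on each half-line. In particular $|v(k)-v(k')|\ge K^{-C}|k-k'|$.

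For two varying legs, split the range according to the signs of the momenta. If the types are equal, then $\Omega''$ has a fixed sign and $|\Omega''|\ge K^{-C}$. If they are opposite, then $|\Omega'|\ge K^{-C}|\xi|$. In both cases $w$ is monotone on a bounded number of intervals, so its sum is at most its integral plus $C\tau/R$. This gives (i).

For (ii), it suffices to treat three legs. If two have opposite types, apply (i) to them and sum over the third. If all types agree, we may assume that $|p_1-p_2|$ is the largest difference. For fixed $p_3$ we then have $|\Omega'|\ge K^{-C}|p_3-\xi/3|$, and we conclude in the same way.

For (iii), by (i) we may assume that the types are opposite. Let $\mu$ be the least $|y|$ among the other three legs, so that $|m|\la\mu$. If $|\xi|\ge c\mu^2$, then $\mu\min(\tau,|\xi|^{-1})\lesssim\tau^{1/2}$ and (i) applies. Suppose $|\xi|<c\mu^2$. Three momenta with sum zero satisfy $|y_3+y_4+y_5|\ge(2-\sqrt2)\min|y_l|$. The varying pair and the defect $\xi$ change $\sum y_l$ by $O(|\xi|^{1/2})$. Since $\gamma$ is odd and Lipschitz, it contributes $O(\eps^2K^C\mu^2)$ to $\Omega$. For small $c$ we obtain $|\Omega|\gtrsim\mu$, and hence $|m|w\la1$.
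\end{proof}

\subsection{Cutting the quartic vertices}
We call a timed vertex of order $2$ an {\it exchange}. Splitting the sum into finitely many parts, we may label its legs so that $p_1,p_2>0>p_3,p_4$ and $|\xi|\le|\xi'|$, where
\[
\xi=p_1+p_3,\qquad \xi'=p_1+p_4 .
\]
The pairs $(1,3)$ and $(2,4)$ are its two {\it strands}. The exchange is {\it turning} if one strand has both legs backward and the other has both legs forward.

Since $y_1^2+y_2^2=y_3^2+y_4^2$, we have
\[
2(y_1+y_3)(y_1+y_4)=\Omega_0\,(y_1-y_2+y_3+y_4).
\]
Also $|\xi|\la|y_1+y_3|$, $|\xi'|\la|y_1+y_4|$ and $|\Omega-\Omega_0|\la\eps^2|\xi\xi'|$. Hence $|(y_1+y_3)(y_1+y_4)|\la|\Omega|$, and the same holds with $1$ replaced by $2$. Using (V2), we conclude that
\begin{equation}\label{exch}
w_v\la\min(\tau,|\xi\xi'|^{-1})\le\min(\tau,\xi^{-2}),\qquad w_v\la\min(\tau,|\xi'|^{-1})\ \text{ if $v$ is turning}.
\end{equation}

Cut every exchange into its two strands. The diagram falls into {\it components}. Each is a closed curve or a connected graph whose vertices are not exchanges. Let $\Gc$ be the connected multigraph whose nodes are the components and whose edges are the exchanges.

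In any decoration the numbers $\xi$ form a flow on $\Gc$. They are therefore determined by their values off any spanning tree. Once they are fixed, the components are decorated independently, and the decorations of each lie in a translate of its lattice of flows. The circuit ranks of $\Gc$ and of the components add up to $\chi$.

Consider the components that do not contain the root. Such a component is {\it light} if all its vertices are timed, of order $4$, and are neither sinks nor mirror images of sinks. Closed curves are light. Otherwise it is {\it heavy}.

\subsection{Counting inside a component}

\begin{lem}\label{comp}
For fixed values of the $\xi$, the sum of $\prod w_v$ over the decorations of a component is $\la\prod B_v$. There is an extra factor $\Lambda^{-2}$ for a heavy component, and for the component of the root in cases (a) and (b) of Proposition \ref{diagram}.
\end{lem}

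\begin{proof}
Call the component $G$. We have the trivial bounds
\begin{equation}\label{triv}
w_v\la B_v\Lambda^{4-j}\quad(v\text{ timed},\ j\ge4),\qquad w_v\la B_v\Lambda^{-j}\quad(v\text{ instantaneous}).
\end{equation}
Divide the legs of a vertex $v$ into {\it groups}. Each loop is a group, and the legs entering one connected piece of $G-v$ form a group. We may sum first over the decorations of $G-v$ and then over the legs of $v$. The only constraint on these legs is that each group has a fixed momentum sum. So $v$ has $f_v=\chi(G)-\chi(G-v)$ free momenta.

{\it Case 1: $G$ has $n\geq1$ vertices of odd order.} Then $n\ge2$ by parity. Remove the timed vertices of order $3$ one at a time, in decreasing order of $\tau_v$, computing each $f_v$ in the graph that remains. If $f_v\ge1$, some group has two legs. If $f_v\ge3$, some group has three. Since $f_v\le4$, Lemma \ref{base} shows that $v$ costs
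\[
\tau_v(\tau_v^*)^{-f_v/4}=q(\tau_v)(\tau_v^*)^{1/2-f_v/4}.
\]
Let $A\neq\varnothing$ be an initial segment of this ordering. For a connected piece $Z$ of $G-A$, let $e(Z)\ge1$ be the number of edges joining it to $A$. Each vertex of $A$ has five legs, so
\[
\sum_{v\in A}f_v=\chi(G)-\chi(G-A)=\tfrac32|A|+1+\sum_Z\big(\tfrac12e(Z)-1\big).
\]
A piece with $e(Z)=1$ contains an odd vertex, so there are at most $n-|A|$ such pieces. Hence $\sum_Af_v\ge2|A|+1-n/2$, and
\[
\sum_{v\in A}\big(\tfrac12-\tfrac14f_v\big)\le\tfrac18(n-2)\le\tfrac14(n-2).
\]
Summation by parts gives $\prod(\tau_v^*)^{1/2-f_v/4}\le\Lambda^{n-2}$. For order $3$ we have $q(\tau_v)=B_v\Lambda^{-1}$, and every other odd vertex gains $\Lambda^{-1}$ by \eqref{triv}. The total is $\la\Lambda^{-2}\prod B_v$.

{\it Case 2: all vertices are even.} Then all groups have even size, and \eqref{triv} gives $\prod B_v$. An instantaneous vertex, or a timed one with $j\ge6$, gains $\Lambda^{-2}$.

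Suppose $G$ contains a sink of order $4$, or its mirror image. We claim that it costs $q(\tau)=B_v\Lambda^{-2}$. This follows from Lemma \ref{base} unless all its groups are pairs of opposite type. In that case let $\xi_i$ be the momentum sum of largest modulus, and sum over that pair. By (V4) the cost is $|\xi_i|^{1/2}(\min(\tau,|\xi_i|^{-1})+\tau/R)\la q(\tau)$.

It remains to treat the root in case (b). The first copy of $F$ has three legs, so some group contains a leg from each copy. When these two legs vary, $|\Omega_F'|\ge K^{-C}$. Summing the weight of the root gives $\la\Lambda^{-2}+R^{-1}\le2\Lambda^{-2}$.
\end{proof}

\subsection{Two forests}
We use two classical results on matroids.
\begin{itemize}
\item[(M1)] Two matroids on a finite set $E$, with rank functions $r_1,r_2$, have disjoint bases if $|E\setminus E'|\ge\sum_i(r_i(E)-r_i(E'))$ for all $E'\subset E$. This is a form of the matroid union theorem; see \cite[Chapter 42]{Sch}.
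\item[(M2)] If $\mathcal B_1,\mathcal B_2$ are bases of a matroid and $E_0\subset\mathcal B_1$, there is $Z\subset\mathcal B_2$ such that $(\mathcal B_1\setminus E_0)\cup Z$ and $(\mathcal B_2\setminus Z)\cup E_0$ are bases \cite{Gr}.
\end{itemize}
Double every turning edge of $\Gc$. Let $\Gc'$ be obtained from $\Gc$ by identifying all heavy nodes with the root node.

\begin{lem}\label{trees}
There are edge-disjoint spanning trees $\mathcal T$ of $\Gc$ and $\mathcal T'$ of $\Gc'$.
\end{lem}

\begin{proof}
Apply (M1) to the two graphic matroids. A set $E'$ partitions the nodes of $\Gc$ into connected parts. We need to show that the number of edges between different parts is at least the number of parts not containing the root, plus the number of parts consisting only of light nodes.

Let $\mathcal P$ be a part not containing the root. Let $v$ be the first vertex in the list that lies in $\mathcal P$ or has a strand in $\mathcal P$. No leg of $v$ belonging to $\mathcal P$ points backward. If $v$ is not an exchange, it is therefore the mirror image of a sink, and $\mathcal P$ lies in the second half of the list. If $v$ is an exchange, it has a backward leg. So $v$ joins $\mathcal P$ to another part, and its strand in $\mathcal P$ points forward.

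Symmetrically, the last such vertex is either a sink, in which case $\mathcal P$ lies in the first half, or an exchange to another part whose strand in $\mathcal P$ points backward. Thus $\mathcal P$ selects at least one crossing exchange. It selects two distinct ones if all its nodes are light.

An exchange has both backward and forward legs. If two parts select it, it is therefore first for one and last for the other. Such an exchange is turning, and it has been doubled.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diagram}]
Take $\mathcal T,\mathcal T'$ as in Lemma \ref{trees}. In $\Gc$, the edges of $\mathcal T'$ form a forest. It attaches every light node by a unique path to a node that is not light. Fix all the $\xi$, and sum over the light components, beginning with the leaves of this forest.

A light component has even degrees, so it has no bridge. The momentum on any one of its strands can thus be taken as a free coordinate. We choose the strand of the exchange that joins the component to its parent. This amounts to summing over the variable $\xi'$ of that exchange. We use \eqref{triv} for the vertices of light components. For exchanges outside $\mathcal T'$ we use the bound $\min(\tau,\xi^{-2})$.

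Next we apply Lemma \ref{comp} to the remaining components. Finally we sum over $\xi$ for the exchanges outside $\mathcal T$. By \eqref{exch}, the cost of an exchange is as follows.
\[
\begin{array}{ll}
\text{in neither tree:}&\sum_\xi\min(\tau,\xi^{-2})\la q(\tau),\\[2pt]
\text{in $\mathcal T'$ only:}&\sum_{\xi,\xi'}\min(\tau,|\xi\xi'|^{-1})\la q(\tau)(\tau^*)^{-1/2},\\[2pt]
\text{in $\mathcal T$ only:}&\tau=q(\tau)(\tau^*)^{1/2},\\[2pt]
\text{in both (turning):}&\sum_{\xi'}\min(\tau,|\xi'|^{-1})\la q(\tau).
\end{array}
\]
If there are $n_H$ heavy nodes, we obtain
\begin{equation}\label{pass}
\mathfrak A\la\Lambda^{-2n_H}\prod_vB_v\prod_{e\in\mathcal T}(\tau_e^*)^{1/2}\prod_{e\in\mathcal T'}(\tau_e^*)^{-1/2}.
\end{equation}

Now add a set $E_0$ of $n_H$ new edges, joining the heavy nodes to the root node. Both $\mathcal T$ and $\mathcal T'\cup E_0$ are spanning trees of the enlarged graph. By (M2) there is $Z\subset\mathcal T$, with $|Z|=n_H$, such that the pair $(\mathcal T'\cup Z,\mathcal T\setminus Z)$ also satisfies Lemma \ref{trees}. The geometric mean of the two bounds \eqref{pass} is
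\[
\Lambda^{-2n_H}\prod_vB_v\prod_{e\in Z}(\tau_e^*)^{1/2}\le\prod_vB_v .
\]
In cases (a) and (b), both bounds contain the extra factor from Lemma \ref{comp}.
\end{proof}

\section{Treatment of the remainder}\label{remainder}

We prove Proposition \ref{stab}. Put $\rho=\lceil30/\sigma\rceil$, and let $d$ be an integer that is large in terms of $\rho$ and $s_0$. Take $s_*=31d$. We linearize at
\[
U=U^a+\widetilde U,\qquad \widetilde U\text{ smooth},\qquad\|\widetilde U\|_d\le\eps^{200}.
\]
By Lemma \ref{DN}, the functions $B,V,a-1,\alpha-x$ are $O(\eps^{1/2})$ together with $d-C$ derivatives. Property (A3) holds for $U$, with $\eps^{100}$ in place of $\eps^{200}$. The linear problem is solvable because $a>0$; see \cite{La}.

\begin{prop}\label{tame}
Let $D\Fc(U)\dot U=f'$ and $\dot U(0)=f''$, and write $f=(f',f'')$. For $s\le28d$,
\[
\|\dot U\|_s\le\eps^{-C_s}\big(\|f\|_{s+d}+\|\widetilde U\|_{s+d}\|f\|_d\big),
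\]
where $C_s$ depends only on $s$ and $\delta$.
\end{prop}

We work with $w=(\zeta,\Theta)$ and the space $E=H^{-1/4}\times H^{1/4}$. In the next two subsections $f$ denotes the right-hand side of \eqref{linear}.

\subsection{Conservation of wave action}

\begin{lem}\label{action}
Every solution of \eqref{linear} satisfies
\[
\|w(t)\|_E\lesssim\|w(0)\|_E+\int_0^t\big(\|f\|_E+\|w\|_{H^{-\rho}}\big)\,ds .
\]
\end{lem}

\begin{proof}
Let $\mu$ be smooth, even and positive, with $\mu(\xi)=|\xi|$ for $|\xi|\ge1$. Then $G(h)-\mu(D)$ maps $H^{-\rho}$ to $H^\rho$. We use the $S^m_{1,0}$ calculus for periodic symbols, whose constants do not depend on $R$. For an operator $\mathsf Z$ equal to its transpose, the operator
\[
\mathsf R(\mathsf Z)=\partial_t\mathsf Z+\partial_xV\mathsf Z-\mathsf ZV\partial_x+\mathsf Za\mathsf Z+\mu(D)
\]
is also equal to its transpose. Define
\[
\mathsf Z_0=ia^{-1/4}\mu(D)^{1/2}a^{-1/4},\qquad \mathsf Z_{j+1}=\mathsf Z_j+\tfrac i4\big(\mathsf A\mathsf R(\mathsf Z_j)+\mathsf R(\mathsf Z_j)\mathsf A^T\big),
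\]
where $\mathsf A=a^{-1/2}\mu(D)^{-1/2}$. By induction, $\mathsf R(\mathsf Z_j)$ has order $(1-j)/2$ and size $O(\eps^{1/2})$. Stop when the order is below $-2\rho$, and write $\mathsf Z=\mathsf P+i\mathsf Q$ with $\mathsf P,\mathsf Q$ real. Then $\mathsf Q$ is a small perturbation of $\mu(D)^{1/2}$, so it is positive and invertible.

The function $v=\zeta+\mathsf Z\Theta$ satisfies
\[
\langle\mathsf Q^{-1}v,v\rangle=\langle\mathsf Q^{-1}(\zeta+\mathsf P\Theta),\zeta+\mathsf P\Theta\rangle+\langle\mathsf Q\Theta,\Theta\rangle\approx\|w\|_E^2 .
\]
With $\mathsf B=\partial_xV+\mathsf Za$, direct substitution gives
\[
\partial_tv+\mathsf Bv=\big(\mathsf R(\mathsf Z)+G(h)-\mu(D)\big)\Theta+f_1+\mathsf Zf_2,\qquad \partial_t\mathsf Q+\mathsf B\mathsf Q+\mathsf Q\mathsf B^*=\operatorname{Im}\mathsf R(\mathsf Z).
\]
Therefore $|\partial_t\langle\mathsf Q^{-1}v,v\rangle|\lesssim\|w\|_E(\|f\|_E+\|w\|_{H^{-\rho}})$.
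\end{proof}

\subsection{Localization and low frequencies}
Let $L=\eps^{-100}$. For $x_0\in\T_R$ define
\[
\varpi=\varpi_{x_0}(x)=\Big(1+\frac{4R^2}{L^2}\sin^2\frac{x-x_0}{2R}\Big)^{-3/8}.
\]
Then $\|\varpi\|_{L^2}\lesssim L^{1/2}$, $|\partial_x^j\varpi|\lesssim L^{-1}\varpi$ for $j\ge1$, and $\varpi(x)/\varpi(x')\le(1+|x-x'|/L)^{3/4}$. Put
\[
\nf=\sup_{t,x_0}\|\varpi w\|_E,\qquad \df=\sup_{t,x_0}\big(\|\varpi w(0)\|_E+\|\varpi f\|_E\big).
\]

\begin{lem}\label{low}
We have $\nf\le\eps^{-64}\df$.
\end{lem}

\begin{proof}
The kernel of $[\varpi,G(h)]\varpi^{-1}$ is $\varpi(x)/\varpi(x')-1$ times that of $G(h)$. For $|x-x'|\le1$ it is a truncated Hilbert kernel with a coefficient $O(L^{-1})$, plus a term $O(L^{-1})$. Elsewhere it is $O(L^{-3/4}|x-x'|^{-5/4})$. So this operator has norm $O(L^{-3/4})$ on $L^2$. The commutators with the transport terms are $O(L^{-1})$. Thus $\varpi w$ solves \eqref{linear} with a source of size $O(\df+\eps^{75}\nf)$ in $E$.

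Pair $\varpi\dot U$ with the function $Y$ of (A3) and integrate in time. Since $T\le\eps^{-4}$, this gives, for all $t$ and $x_1$,
\[
|\Pi(\varpi_{x_1}\dot h)(x_1)|+|\Pi\partial_x(\varpi_{x_1}\dot\phi)(x_1)|\lesssim\mathfrak b:=\eps^{-5}\df+\eps^{70}\nf .
\]
The ratio $\varpi_{x_0}/\varpi_{x_1}$ equals $\varpi_{x_0}(x_1)(1+O(L^{-1}\langle x-x_1\rangle^2))$, with corresponding bounds for its derivatives. The kernel of $\Pi$ decays rapidly. So the same expressions with the weight $\varpi_{x_0}$ are $O(\varpi_{x_0}(x_1)\mathfrak b)$. Take $L^2$ norms in $x_1$, and use $K^{3-\rho}\le\eps^{20}$ for the frequencies above $K$. We obtain
\[
\|\varpi\zeta\|_{H^{1-\rho}}+\|\partial_x(\varpi\dot\phi)\|_{H^{1-\rho}}\lesssim\eps^{-55}\df+\eps^{20}\nf .
\]
The same bound follows for $\partial_x(\varpi\Theta)$ in $H^{-\rho}$. Integrating the equation for $\varpi\Theta$ in time gives $\|\varpi w\|_{H^{-\rho}}\lesssim\eps^{-59}\df+\eps^{16}\nf$. Lemma \ref{action}, applied to $\varpi w$, now gives $\nf\lesssim\eps^{-63}\df+\eps^{12}\nf$.
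\end{proof}

\subsection{High frequencies}
Let $X(t,\beta)$ be the flow of $V$, so that $\partial_tX=V(t,X)$ and $X(0,\beta)=\beta$.

\begin{lem}\label{stretch}
We have $|\log X_\beta|\lesssim\eps^{\delta/2}$ on $[0,T]$.
\end{lem}

\begin{proof}
Write $D_t=\partial_t+V\partial_x$, and evaluate $J$ and $\Cc$ at $U^a$. By Lemma \ref{Jlem}, (A1) and (A2),
\[
V_x=D_tJ-\Cc+O(\eps^{4-C\sigma}),\qquad V+D_t(Hh^a)=O(\eps^{2-C\sigma}).
\]
On an interval of length at most $\Lambda^2$ starting at $t_0$, put $W=\int_{t_0}^t\Cc$. By (A4) and $\eps\Lambda\le1$,
\[
D_t\big(W+(Hh^a)W_x\big)=\Cc+O(\eps^{4-C\sigma}).
\]
Now integrate $\partial_t\log X_\beta=V_x(t,X)$ over $O(T\Lambda^{-2})$ such intervals. This gives
\[
|\log X_\beta|\lesssim\eps^{-C\sigma}\big(\eps+\eps^4T+\eps^3\Lambda\cdot T\Lambda^{-2}\big),
\]
and \eqref{small} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tame}]
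Put $A_j=1+\|\widetilde U\|_{j+C}$. The equation for $\partial_\beta^jX$ is linear, with propagator $X_\beta(t)/X_\beta(s)\approx1$. By induction and interpolation, $\|X-\beta\|_{C^j_\beta}\le\eps^{-C_j}A_j$. The same bound holds for the inverse map.

Define $w^\#=(X_\beta\,\zeta\circ X,\,\Theta\circ X)$, and define $f^\#$ in the same way. By \eqref{conf}, the system \eqref{linear} becomes
\[
\partial_t\zeta^\#=(|D|+S_{\alpha\circ X})\Theta^\#+f_1^\#,\qquad \partial_t\Theta^\#=-a^\#\zeta^\#+f_2^\#,\qquad a^\#=(a\circ X)/X_\beta .
\]
This change of variables is bounded in both directions on $E$. It changes the weights by bounded factors, since $|X-\beta|\le T\le L$. So Lemma \ref{low} also holds for the new system.

Let $\nf_r$ and $\df_r$ be the analogues of $\nf$ and $\df$ for this system, with $E$ replaced by $H^{r-1/4}\times H^{r+1/4}$. Apply Lemma \ref{low} to $\partial_\beta^jw^\#$. The commutator with $S_{\alpha\circ X}$ has a smooth kernel that decays like $\langle\beta-\beta'\rangle^{-2}$. The commutator with $a^\#$ has order $j-1$, and it is measured in $H^{1/4}$. Hence
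\[
\nf_j\le\eps^{-C_j}\Big(\df_j+A_{j+3}\nf_0+\sum_{i=1}^jA_{i+1}\nf_{j-i+1/2}\Big).
\]
With $\theta=(i-\frac12)/j$, interpolation bounds the $i$-th term of the sum by a constant times $\nf_j^{1-\theta}(A_{j+2}\nf_0)^\theta$. Young's inequality and Lemma \ref{low} give
\[
\nf_j\le\eps^{-C_j}(\df_j+A_{j+3}\df_0),
\]
with a larger $C_j$. Now use $\|\varpi\|_{L^2}\lesssim L^{1/2}$ for the data and Sobolev embedding near $x_0$ for the solution, and return to the original variables. This bounds the space derivatives. Time derivatives follow from \eqref{linear}, each at the cost of one space derivative in H\"older norms.
\end{proof}

\subsection{Proof of Proposition \ref{stab}}
Set $\Phi(\widetilde U)=(\Fc(U^a+\widetilde U),\,U^a(0)+\widetilde U(0)-U_{\rm in})$. Let $A$ be a power of $1/\eps$, depending only on $d$ and $\delta$, that dominates the constants in Proposition \ref{tame}. By Lemma \ref{DN} we may also assume that, for $\|\widetilde U\|_{4d},\|W\|_{4d}\le\eps^{200}$ and $s\le29d$,
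\begin{gather*}
\|\Phi(\widetilde U)\|_s\le A(1+\|\widetilde U\|_{s+d}),\qquad \|\Phi(\widetilde U+W)-\Phi(\widetilde U)-D\Phi(\widetilde U)W\|_{3d}\le A\|W\|_{4d}^2,
\end{gather*}
and that $D\Phi(\widetilde U)$ maps $C^{4d}$ to $C^{3d}$ with norm at most $A$.

Let $\mathsf S_\theta$ be the usual smoothing operators on $[0,T]\times\T_R$, defined by extension in time and convolution. Their bounds are uniform in $T,R\ge1$. Put $\theta_0=\eps^{-200}A^4$ and $\theta_{n+1}=\theta_n^{3/2}$. Starting from $\widetilde U_0=0$, define
\[
D\Phi(\widetilde U_n)W_n=-\Phi(\widetilde U_n),\qquad \widetilde U_{n+1}=\widetilde U_n+\mathsf S_{\theta_n}W_n .
\]
Let $e_n=\|\Phi(\widetilde U_n)\|_{3d}$ and $b_n=1+\|\widetilde U_n\|_{30d}$. Proposition \ref{tame} gives $\|W_n\|_{2d}\lesssim Ae_n$ and $\|W_n\|_{28d}\lesssim A^2b_n$. Therefore
\[
b_{n+1}\lesssim A^2\theta_n^{2d}b_n,\qquad e_{n+1}\lesssim A^3\big(\theta_n^{-24d}b_n+\theta_n^{4d}e_n^2\big).
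\]
Choose $M_*$ so that $\eps^{M_*}\le\theta_0^{-10d}$. By (A2) and induction,
\[
b_n\le\theta_n^{6d},\qquad e_n\le\theta_n^{-10d},\qquad\|\widetilde U_{n+1}-\widetilde U_n\|_{4d}\le\theta_n^{-7d}.
\]
The iterates thus stay in the ball $\|\widetilde U\|_{4d}\le\eps^{200}$, and they converge to a zero of $\Phi$.\qed

\section{Normal forms and proof of Proposition \ref{normal}}\label{nf}

The expansion of $G(h)$ in \cite{CS93} gives
\[
\Hc_3=\frac12\int h\big(\phi_x^2-(|D|\phi)^2\big),\qquad \Hc_4=\frac12\int\big(h^2\phi_{xx}|D|\phi+h|D|\phi\cdot|D|(h|D|\phi)\big).
\]
The vector field of $\mathcal K$ is $\big(\frac12|D|(Hh)^2,\ H(Hh\cdot|D|\phi)\big)$.

{\bf Step 1: the cubic terms.} The identity $2H(fHf)=(Hf)^2-f^2$ gives
\[
\Xc_0\Hc_2=\int Hh\,\phi_x\,H\phi_x=\Hc_3 .
\]
Hence $\widetilde\Hc_3=0$ and $\widetilde\Hc_4=\Hc_4-\frac12\Xc_0\Hc_3$.

{\bf Step 2: the quartic terms.} Write $h=\sum h_ke^{ikx}$ and $\phi=\sum\phi_ke^{ikx}$. Put $s_j=\sgn k_j$ and $x_j=|k_j|$. As coefficients of $2\pi R\,x_3x_4\,h_{k_1}h_{k_2}\phi_{k_3}\phi_{k_4}$, the symbols of $\Hc_4$ and $\Xc_0\Hc_3$ are, respectively,
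\[
\tfrac12\big(|k_1+k_3|-x_3\big),\qquad \tfrac14s_1s_2(1+s_3s_4)|k_1+k_2|+s_2s_3|k_1+k_3|+s_2(k_2+k_4).
\]
After symmetrizing in $(k_1,k_2)$ and in $(k_3,k_4)$, the symbol of $\widetilde\Hc_4$ is $\mathfrak q/4$, where
\begin{align*}
\mathfrak q={}&-x_3-x_4+\tfrac12(2-s_2s_3-s_1s_4)|k_1+k_3|+\tfrac12(2-s_1s_3-s_2s_4)|k_1+k_4|\\
&-(x_1+x_2)\mathbf 1_{s_1\ne s_2}-s_1s_2|k_1+k_2|\mathbf 1_{s_3=s_4}.
\end{align*}
Up to symmetry there are four sign patterns. Using $\sum k_j=0$, we find
\[
\begin{array}{ll}
(+,+,-,-):&\mathfrak q=2|x_1-x_3|+2|x_1-x_4|-2(x_1+x_2)=-4\min x_j,\\
(+,-,+,-):&\mathfrak q=x_1+x_3-x_2-x_4=0,\\
(+,+,+,-):&\mathfrak q=x_1+x_2+x_3-x_4=0,\\
(+,-,-,-):&\mathfrak q=x_2+x_3+x_4-x_1=0.
\end{array}
\]
Substituting $h_p=\eps R^{-1/2}\sum_\iota z_b/2$ and $\phi_p=\eps R^{-1/2}\sum_\iota z_b/(2iy_b)$, and symmetrizing, gives \eqref{M4}.

{\bf Step 3: higher order terms.} Consider functionals that are quadratic in $\phi$, with homogeneous symbols $\mathfrak m$ symmetric in the frequencies of $h$ and in those of $\phi$. Call $\mathfrak m$ {\it admissible} if, on bounded sets, it has three properties: it is Lipschitz, it vanishes whenever one frequency vanishes, and it is $O(|kk'|)$, where $k,k'$ are the frequencies of $\phi$.

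The symbol of $\Hc_r$ is admissible for $r\ge3$. Indeed, by the recursion in \cite{CS93}, each term of $G(h)$ is a product of factors $h$, $D$ and $|D|$ that begins and ends with $D$ or $|D|$. The vanishing in the frequencies of $h$ follows from $G(h+c)=G(h)$.

The operator $\Xc_0$ preserves admissibility. Up to a constant, the new symbol is
\[
-\sum_{\{i,j\}}s_is_j|k_i+k_j|\,\mathfrak m^{ij}-\sum_{i,j}s_i\sgn(k_i+k_j)|k_j|\,\mathfrak m^{ij}.
\]
Here $\mathfrak m^{ij}$ is $\mathfrak m$ with $k_i,k_j$ merged into $k_i+k_j$. The first sum is over pairs of frequencies of $h$. In the second, $k_i$ is a frequency of $h$ and $k_j$ is a frequency of $\phi$. Every term is $O(|kk'|)$ and is Lipschitz in each orthant. As a frequency $k_i$ of $h$ tends to zero, the terms in which it is not merged tend to zero. The others tend to $-s_i\mathfrak m\sum_{j\ne i}k_j=0$. So the new symbol vanishes on the coordinate hyperplanes, and it is Lipschitz across them.

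Since $\Xc_0\Hc_2=\Hc_3$, every $\widetilde\Hc_r$ with $r\ge4$ has an admissible symbol. Up to a constant, $M_r$ is the symmetrization of $\mathfrak m/(y_by_{b'})$, where $b,b'$ are the labels of the two factors $\phi$. The bounds $|\mathfrak m|\lesssim|kk'|$ and $|\mathfrak m|\lesssim|k_j|$, together with their geometric mean, give $|M_r|\lesssim\min|y_j|$ on the unit sphere. Finally $M_r$ is homogeneous of degree $2r-4$ in $y$, which gives \eqref{Hr}.\qed

\end{document}
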